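# Random walks in Dirichlet environment obey a sharp infrared bound, up to infinite disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Green function of the directed edge reinforced random walk, run in its natural continuous time, is dominated as a quadratic form by the Green function of the underlying electrical network. The constant is 1, on every Eulerian graph and at every strength of reinforcement. This uniformity gives access to the infinite disorder limit of random walks in Dirichlet environment, which is the minimal spanning arborescence with exponential edge costs. We show that on every transient Cayley graph, in particular on $\mathbb Z^d$ for $d\ge3$, this arborescence has an almost sure infinite volume limit whose trees all have one end. For $d\ge5$ there are infinitely many trees.

## 1. Introduction

Little is known about multidimensional random walks in random environment when there is no drift and the disorder is strong. In dimension $d\ge3$, small isotropic perturbations of the simple random walk are handled by renormalization [3, 2, 22]. The recent solution of the ballisticity conjecture [13] concerns walks that escape in some direction. Neither covers Kalikow's question [7], whether every elliptic i.i.d. environment is transient for $d\ge3$. The difficulty is to show that strong disorder does not produce traps on all scales.

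Random walks in Dirichlet environment (RWDE) are the main example where this can be done. Their annealed law is a directed edge reinforced random walk [4]. Sabot [17] found that the Dirichlet law is stable under time reversal, and deduced transience in $d\ge3$ for all weights. Time reversal also yields the invariant measure seen from the particle [18, 1]; see the survey [20]. However, the integrability exponent of the Green function obtained in [17] tends to zero with the weights. These results therefore do not describe the limit of infinite disorder.

That limit is a classical optimization problem. Give independent exponential costs to the directed edges, and choose one edge out of each vertex so as to minimize the total cost without creating a cycle. The optimum is the *minimal spanning arborescence*. Ray and Sen [15] began its study on infinite graphs and observed that it arises as a limit of Wilson's algorithm. They constructed the infinite volume limit on a class of transient trees. On nonamenable unimodular graphs they proved that it is one-ended, assuming a condition that guarantees its existence. To our knowledge, existence was not known on $\mathbb Z^d$ for any $d\ge2$.

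We prove an estimate on RWDE that loses nothing as the disorder grows, and we apply it to this limit.

We first describe the results on $\mathbb Z^d$. Fix positive weights $\alpha_1,\dots,\alpha_{2d}$ for the unit vectors $e_1,\dots,e_{2d}$, where $e_{i+d}=-e_i$, and fix $a\ge0$. Consider the process that crosses a directed edge $e$ leaving its current position at rate $\alpha_e+an_e$, where $n_e$ counts the earlier crossings of $e$. For $a>0$ its jump chain is the annealed RWDE with weights $\alpha_i/a$, so $a$ measures the disorder. Let $u(x,y)$ be the expected total time spent at $y$ when starting from $x$. Let $g$ be the Green function of the symmetric walk that jumps by $\pm e_i$ at rate $(\alpha_i+\alpha_{i+d})/2$. Write $B_L$ for the ball of radius $L$ about the origin.

**Theorem 1.** *Let $d\ge3$. For every $a\ge0$ and every finitely supported $\nu:\mathbb Z^d\to\mathbb R$,*
$$0\le\sum_{x,y}\nu(x)u(x,y)\nu(y)\le\sum_{x,y}\nu(x)g(x,y)\nu(y).$$

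Now let $(U_e)$ be independent exponential variables with rates $\alpha_e$. An *arborescence* of a finite set $K$ is a choice of one edge out of each vertex of $K$ that contains no cycle. Following its edges therefore leads out of $K$. Let $T_K$ be the a.s. unique arborescence of $K$ with least total cost.

**Theorem 2.** *Let $d\ge3$.*

*(i) Almost surely $T_K$ converges to a forest $T$ as $K\uparrow\mathbb Z^d$. For $L\ge2$, with probability at least $1-C(\log L)/L$, the edge out of the origin is the same in all the $T_K$ with $K\supset B_L$.*

*(ii) Almost surely every tree of $T$ has exactly one end.*

*(iii) The expected number of points of $B_L$ on the path of $T$ from the origin to infinity is at most $CL^2$.*

*(iv) If $d\ge5$, then $T$ has infinitely many trees almost surely. Two independent uniform points of $B_L$ lie in the same tree with probability at most $CL^{4-d}$.*

**Remark 1.** Theorem 1 plays the role of the infrared bound for spin systems [5], with time reversal in place of reflection positivity. The upper bound is an equality when $a=0$ and the weights are symmetric. It contains the transience theorem of [17]: if $N_0$ is the number of visits to the origin and $\bar\alpha=\sum_i\alpha_i$, it gives
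$$E\log(1+aN_0/\bar\alpha)\le a\,g(0,0).$$
The closest earlier estimates are the comparisons between the escape probability from one point and the effective resistance, in [17] and [20].

**Remark 2.** Parts (ii) and (iv) match Pemantle's results for the uniform spanning forest [14]. For the undirected minimal spanning forest, the corresponding questions were raised in [12] and [10]. Our method does not apply to that model.

**Remark 3.** We do not solve Kalikow's problem for general laws; the Dirichlet structure is essential below. We also leave open the number of trees for $d=3,4$ and the existence of $T$ for $d=2$.

The proof of Theorem 1 writes a linear functional of the local times as the difference of a forward and a backward martingale. This is in the spirit of Lyons and Zheng [11], but both martingales belong to annealed reinforced walks.

Section 2 defines the walk on directed graphs and Section 3 states the general results. Section 4 contains the time reversal identities, and Section 5 proves the infrared bound. Section 6 controls returns from far away as $a\to\infty$. Sections 7 and 8 treat the arborescence.

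## 2. Reinforced walks on directed graphs

Let $G=(V,E)$ be an infinite, locally finite, strongly connected directed graph. Multiple edges are allowed. An edge $e$ has tail $\underline e$ and head $\overline e$. For $\theta:E\to\mathbb R$ put
$$\theta^+(x)=\sum_{\underline e=x}\theta_e,\qquad \theta^-(x)=\sum_{\overline e=x}\theta_e,\qquad \operatorname{div}\theta=\theta^+-\theta^-.$$
Positive weights $(\alpha_e)$ are *Eulerian* if $\operatorname{div}\alpha=0$. We write $\alpha_x=\alpha^+(x)$.

Fix $a\ge0$. The reinforced walk $(X_k)$ started at $x$ has law $P_x$. It leaves its current position by $e$ with probability proportional to $\alpha_e+an_e$. For a finite path $\sigma$, let $n_e(\sigma)$ count the crossings of $e$ and let $n_x(\sigma)$ count the departures from $x$. With $[s]_n=s(s+a)\cdots(s+(n-1)a)$, the walk begins with $\sigma$ with probability
$$w^\alpha(\sigma)=\frac{\prod_e[\alpha_e]_{n_e(\sigma)}}{\prod_x[\alpha_x]_{n_x(\sigma)}}.\tag{2.1}$$
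This depends only on the counts. So a concatenation $\eta\gamma$ satisfies
$$w^\alpha(\eta\gamma)=w^\alpha(\gamma)\,w^{\alpha+an(\gamma)}(\eta).\tag{2.2}$$

For $a>0$, let the $W_e$ be independent gamma variables of shapes $\alpha_e/a$, and put $\omega_e=W_e/W^+(\underline e)$. Then $P_x$ is the average of the law $P_x^\omega$ of the Markov chain with transition probabilities $\omega$ [4].

Define
$$\lambda_k=\frac1{\alpha_{X_k}+a\,\#\{j<k:X_j=X_k\}},\qquad \ell(y)=\sum_k\lambda_k\mathbf 1_{X_k=y},\qquad u(x,y)=E_x[\ell(y)].$$
Since $\lambda_k$ is the mean of the $k$-th holding time, this agrees with the definition of $u$ in the introduction. Counting only the first visit gives
$$P_x(X\text{ visits }y)\le\alpha_y\,u(x,y).\tag{2.3}$$

The *network* of $\alpha$ has conductance $c(x,y)$ equal to half the total weight of the edges between $x$ and $y$, in both directions. Its Laplacian is $\Delta f(x)=\sum_yc(x,y)(f(x)-f(y))$. For finite $K$, let $g_K$ be the inverse of $\Delta$ with zero boundary values outside $K$. Let $g$ be the increasing limit of $g_K$ as $K\uparrow V$. For $\nu$ supported in $K$, Thomson's principle [9] reads
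$$\langle\nu,g_K\nu\rangle=2\min\Big\{\sum_e\frac{\theta_e^2}{\alpha_e}:\ \operatorname{div}\theta=\nu\text{ on }K\Big\}.\tag{2.4}$$
Here $\theta$ is real valued and supported on the edges that meet $K$.

## 3. Statement of the results on general graphs

**Theorem 3.** *Suppose that $\alpha$ is Eulerian and that its network is transient. For every $a\ge0$, the function $u$ is finite, and*
$$0\le\langle\nu,u\nu\rangle\le\langle\nu,g\nu\rangle$$
*for all finitely supported $\nu$. In particular the RWDE is almost surely transient.*

No bound on the degrees or the weights is needed. The last assertion follows from the first, because infinitely many visits to $y$ force $\ell(y)=\infty$. Theorem 1 is a special case.

Now let $G$ be the Cayley graph of a group with a finite symmetric generating set. Give the edge $(x,xs)$ a weight $\alpha_s>0$. These weights are Eulerian, and $\alpha_x$ equals a constant $\bar\alpha$. Assume that the simple random walk on $G$ is transient, so that the network is transient too. Put
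$$\bar g(j)=\sup_{\operatorname{dist}(x,y)\ge j}g(x,y),\qquad \varepsilon(L)=\frac1L\sum_{j=0}^{L-1}\bar g(j).$$
The transition probabilities of the network walk satisfy $p_n(x,y)\le p_{2\lfloor n/2\rfloor}(x,x)$, and they vanish for $n<\operatorname{dist}(x,y)$. Hence $\bar g(j)\to0$ and $\varepsilon(L)\to0$.

Define $U$ and $T_K$ as in the introduction. Let $B(x,L)$ be the ball for the graph distance. Constants $C$ depend only on $G$ and $\alpha$, unless stated otherwise.

**Theorem 4.** *On a transient Cayley graph the following hold.*

*(i) With probability at least $1-C\varepsilon(L)$, the edge out of $x$ is the same in all the $T_K$ with $K\supset B(x,L)$. Hence $T_K$ converges almost surely to a forest $T$.*

*(ii) Almost surely every tree of $T$ has exactly one end.*

*(iii) Let $\Gamma_x$ be the path of $T$ from $x$ to infinity. For every finite set $A$,*
$$\sum_{x,y\in A}\mathbb P(y\in\Gamma_x)\le\bar\alpha\sum_{x,y\in A}g(x,y).$$

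*(iv) If $G$ is nonamenable, or if $G=\mathbb Z^d$ with $d\ge5$, then $T$ has infinitely many trees almost surely.*

## 4. Time reversal

Let $\alpha$ be Eulerian and let $K$ be finite. Merge all vertices outside $K$ into one vertex $\partial$, and discard the edges that do not meet $K$. Let $u_K$ be defined like $u$, for the walk killed at $\partial$. Then $u_K\uparrow u$ as $K\uparrow V$.

An *excursion* is a path from $\partial$ to $\partial$ with no other visit to $\partial$. Give it the mass $N(\sigma)=w^\alpha(\sigma)$, where from now on the factor of the vertex $\partial$ is omitted in (2.1). Thus the first edge $e$ has mass $\alpha_e$, and the rest of the path is the reinforced walk run until it reaches $\partial$. This happens almost surely, since the graph is finite and strongly connected. Local times are counted only on $K$.

Let $\check G$ be the graph with all edges reversed and the same weights. It is again Eulerian. Objects attached to it carry a check. The following lemma is a form of the reversal lemma of [17]. We prove it by comparing path weights, as in [19].

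**Lemma 1.** *Let $x,y\in K$, and put $q(x)=N\big[\sum_k\lambda_k^2\mathbf 1_{X_k=x}\big]$.*

*(a) Reversal of paths maps $N$ to $\check N$. It preserves every $\ell(x)$, and $\check q=q$.*

*(b) $N[\ell(x)]=1$ and $N[x\text{ is visited}]\le\alpha_x$. In particular $q(x)\le1/\alpha_x$.*

*(c) $N[\ell(x)\ell(y)]+q(x)\mathbf 1_{x=y}=u_K(x,y)+u_K(y,x)$.*

*Proof.* An excursion enters each vertex as often as it leaves it, and $\check\alpha_x=\alpha_x$. So reversal preserves (2.1). Both $\ell(x)$ and the sum defining $q(x)$ depend only on the number of visits to $x$. This proves (a).

Let $\sigma$ be a path from $\partial$ to $x$ with no other visit to $\partial$. Its reversal $\check\sigma$ leaves $x$ once more than $\sigma$ does, and leaves every other vertex of $K$ equally often. Therefore
$$\check w(\check\sigma)=\frac{w(\sigma)}{\alpha_x+an_x(\sigma)}.\tag{4.1}$$
As $\sigma$ varies, the left side is the law of the walk on $\check G$ started at $x$ and killed at $\partial$. The right side is the $N$-mass of the excursions that begin with $\sigma$, multiplied by the value of $\lambda_k$ at the end of $\sigma$. Summing over all $\sigma$ gives $N[\ell(x)]=1$. Summing over those with $n_x(\sigma)=0$ gives $N[x\text{ is visited}]\le\alpha_x$.

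Now multiply (4.1) by the local time of $\sigma$ at $y$, counting the final visit if $y=x$. This equals the local time of $\check\sigma$ at $y$. Summing over $\sigma$ gives
$$N\Big[\sum_{j\le k}\lambda_j\lambda_k\mathbf 1_{X_j=y,\,X_k=x}\Big]=\check u_K(x,y).$$
Adding the same identity with $x$ and $y$ exchanged proves (c) with $\check u_K$ on the right. Apply this to $\check G$ and use (a) to obtain (c). ∎

## 5. The infrared bound

### 5.1. Proof of Theorem 3

Let $\nu$ be supported in $K$, and let $\operatorname{div}\theta=\nu$ on $K$. Put $\|\theta\|^2=\sum_e\theta_e^2/\alpha_e$. For an excursion define
$$\Psi=\sum_e\theta_e\sum_{j=0}^{n_e-1}\frac1{\alpha_e+aj},\qquad M^\pm=\Psi-\sum_{x\in K}\theta^\pm(x)\ell(x).$$
Then
$$M^--M^+=\langle\nu,\ell\rangle.\tag{5.1}$$

We follow $M^+$ step by step along the excursion. If the first edge is $e$, it contributes $\theta_e/\alpha_e$. The second moment of this contribution under $N$ is $\sum_{\underline e=\partial}\theta_e^2/\alpha_e$.

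Suppose that at time $k$ the walk is at $x\in K$, with current counts $(n_e)$. It takes the edge $e$ with probability $(\alpha_e+an_e)\lambda_k$. The resulting increment is
$$\frac{\theta_e}{\alpha_e+an_e}-\theta^+(x)\lambda_k.$$
This increment has conditional mean zero. Its conditional variance is
$$\lambda_k\sum_{\underline e=x}\frac{\theta_e^2}{\alpha_e+an_e}-\theta^+(x)^2\lambda_k^2\ \le\ \lambda_k\sum_{\underline e=x}\frac{\theta_e^2}{\alpha_e}-\theta^+(x)^2\lambda_k^2.$$
Sum over $k$, using the orthogonality of martingale increments and $N[\ell(x)]=1$. This gives
$$N[(M^+)^2]\le\|\theta\|^2-\sum_{x\in K}\theta^+(x)^2q(x).\tag{5.2}$$

The functional $M^-$ is the functional $M^+$ of the reversed excursion in $\check G$. By Lemma 1(a), inequality (5.2) therefore also holds with $M^-$ and $\theta^-$.

Since $\nu^2\le2(\theta^+)^2+2(\theta^-)^2$, identity (5.1) now gives
$$N[\langle\nu,\ell\rangle^2]\le2N[(M^+)^2]+2N[(M^-)^2]\le4\|\theta\|^2-\sum_x\nu(x)^2q(x).$$
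In particular each $\ell(x)$ is square integrable. By Lemma 1(c),
$$2\langle\nu,u_K\nu\rangle=N[\langle\nu,\ell\rangle^2]+\sum_x\nu(x)^2q(x),$$
and the right side lies between $0$ and $4\|\theta\|^2$. Minimizing over $\theta$ and using (2.4), we obtain
$$0\le\langle\nu,u_K\nu\rangle\le\langle\nu,g_K\nu\rangle.\tag{5.3}$$
Taking $\nu=\delta_x+\delta_y$ bounds $u_K(x,y)$ uniformly in $K$ and $a$. Letting $K\uparrow V$ proves the theorem. ∎

### 5.2. Applications

**Corollary 1.** *Under the assumptions of Theorem 3, $N[x\text{ is visited}]\ge1/(2g(x,x))$ for every $x\in K$.*

*Proof.* Lemma 1 and the Cauchy–Schwarz inequality give
$$1=N[\ell(x)]^2\le N[x\text{ is visited}]\cdot2u_K(x,x).$$
Now use (5.3). ∎

On a Cayley graph, let $I_a(x,y)$ be the annealed probability that two walks have intersecting ranges, when they start at $x$ and $y$ and move independently in the same environment.

**Corollary 2.** *If $G=\mathbb Z^d$ with $d\ge5$, then for all $a>0$ and $L\ge1$,*
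$$|B_L|^{-2}\sum_{x,y\in B_L}I_a(x,y)\le CL^{4-d}.$$
*If $G$ is nonamenable, the same holds with the bound $C/|B_L|$.*

*Proof.* Two paths with no common vertex use independent parts of the environment. So the probability that the two ranges are disjoint is the same as for walks in independent environments.

Put $v(x,y)=u(x,y)+u(y,x)$, and let $\nu$ be the uniform probability on $B_L$. A union bound and (2.3) show that the average in the statement is at most $\bar\alpha^2\|v\nu\|_2^2$. Theorem 3 says that $0\le v\le2g$ as quadratic forms.

If $G$ is nonamenable, $g$ is a bounded operator on $\ell^2$. Then $\|v\|\le2\|g\|$, and the claim follows.

On $\mathbb Z^d$, both $v$ and $2g-v$ are positive definite convolution kernels. By Bochner's theorem, $v$ has a spectral density $\hat v$ with $0\le\hat v\le2\hat g$. Thus $\|v\nu\|_2\le2\|g\nu\|_2$. Finally $g\nu(z)\le C(L+|z|)^{2-d}$, and for $d\ge5$ the sum of the squares is at most $CL^{4-d}$. ∎

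## 6. Returns from far away

From now on $G$ is a transient Cayley graph. Theorem 3 still allows the number of visits to a point to be exponentially large in $a$. To pass to the limit $a\to\infty$, we must show that these visits all occur before the walk travels far.

Let $R(x,L)$ be the event that the walk leaves $B(x,L)$ and later visits $x$.

**Lemma 2.** *We have*
$$\limsup_{a\to\infty}P_x(R(x,L))\le C\varepsilon(L).$$
*The same holds, with another constant, after the following modification. Choose $z\ne x$ in $B(x,L/2)$, add an edge of weight 1 from $x$ to $z$, and add 1 to the weights along a self-avoiding path from $z$ to $x$.*

*Proof.* In both cases the weights are Eulerian; call them $\beta$. Fix a finite $K\supset B(x,L)$. Let $\mathcal C$ be the set of closed paths from $x$ in $K$ that leave $B(x,L)$ and stop at the first subsequent return to $x$.

Let $\eta$ range over the paths from $\partial$ that stop at their first visit to $x$ and have no other visit to $\partial$. No concatenation $\eta\gamma$ with $\gamma\in\mathcal C$ is an initial segment of another. By Lemma 1(b) and (2.2),
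$$\beta_x\ \ge\ \sum_{\gamma\in\mathcal C}\sum_\eta w^\beta(\eta\gamma)\ =\ \sum_{\gamma\in\mathcal C}w^\beta(\gamma)\,N^{\beta+an(\gamma)}[x\text{ is visited}].$$
Since $\gamma$ is closed, the weights $\beta+an(\gamma)$ are Eulerian. Let $g^\gamma$ be the Green function of their network. Corollary 1 gives
$$\sum_{\gamma\in\mathcal C}w^\beta(\gamma)\le2\beta_x\sup_{\gamma\in\mathcal C}g^\gamma(x,x).\tag{6.1}$$

The quantity $g^\gamma(x,x)$ is an effective resistance to infinity, and we bound it by constructing a flow. Let $m=\lceil L/2\rceil$. Before it first leaves the ball, $\gamma$ visits points at each of the distances $L-m+1,\dots,L$ from $x$. Choose one point at each distance, and let $\nu$ be the uniform probability on them. Then
$$\langle\nu,g\nu\rangle\le m^{-2}\sum_{i,j=1}^m\bar g(|i-j|)\le4\varepsilon(L).$$

Send a unit flow from $x$ to $\nu$ along a spanning tree of this first part of $\gamma$. The edges of that tree have conductance at least $a/2$, so the energy is at most $2|B_L|/a$. Continue from $\nu$ to infinity by the optimal flow of the original network. Conductances have only increased, so its energy is at most $4\varepsilon(L)$. Hence
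$$g^\gamma(x,x)\le4|B_L|/a+8\varepsilon(L).$$
Insert this in (6.1), let $K\uparrow V$, and then let $a\to\infty$. ∎

The first inequality in this proof resembles the conductance martingale used for uniform spanning forests [8].

**Lemma 3.** *For any vertices $z$ and $x$,*
$$\lim_{L\to\infty}\limsup_{a\to\infty}P_z(R(x,L))=0.$$

*Proof.* We may assume that $z\ne x$ and $z\in B(x,L/2)$. First consider the case where the walk visits $x$ before leaving the ball. By the quenched Markov property, this case contributes at most $P_x(R(x,L))$, and Lemma 2 applies.

In the other case, the walk begins with a path $\sigma$ from $z$ that leaves the ball and ends at its first visit to $x$. Let $\beta$ be the modified weights of Lemma 2 and let $f$ be the added edge. Let $D$ be the set of vertices other than $x$ on the chosen self-avoiding path, which we fix independently of $L$.

We have
$$\frac{[\alpha_y+1]_n}{[\alpha_y]_n}\le\exp\sum_{j<n}\frac1{\alpha_y+aj}.$$
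The path $\sigma$ never departs from $x$, and the numerators in (2.1) only increase. Therefore
$$w^\beta(f\sigma)\ge\frac1{\bar\alpha+1}\,w^\alpha(\sigma)\exp\Big(-\sum_{y\in D}\ell_\sigma(y)\Big),$$
where $\ell_\sigma$ is the local time of $\sigma$ for the weights $\alpha$.

By Theorem 3, $E_z\sum_{y\in D}\ell(y)$ is at most a constant $C_D$ independent of $a$. So for every $s>0$, the second case has probability at most
$$C_D/s+(\bar\alpha+1)e^s\,P^\beta_x(R(x,L)).$$
Let $a$, then $L$, then $s$ tend to infinity. ∎

## 7. The infinite volume limit and its number of trees

Given $\omega$, let $T_K^a$ be an arborescence of $K$ chosen with probability proportional to $\prod\omega_e$. This is the same as choosing it proportionally to $\prod W_e$. By Wilson's theorem [23], it can be generated by successive loop-erased walks of law $P^\omega$, with the starting points taken in any order.

For $t>0$ we have $\mathbb P(W_e\le e^{-at})\to e^{-\alpha_et}$ as $a\to\infty$. We may therefore couple the variables through their quantiles so that $-a^{-1}\log W_e\to U_e$ almost surely. A finite $K$ has finitely many arborescences, and their costs are a.s. distinct. Hence
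$$\mathbb P(T_K^a\ne T_K)\longrightarrow0\qquad(a\to\infty).\tag{7.1}$$

*Proof of Theorem 4(i).* Let $K_1,\dots,K_m$ be finite sets containing $B(x,L)$. Use a single walk from $x$ as the first walk of Wilson's algorithm in all of them. The edge out of $x$ in $T^a_{K_i}$ is the edge by which this walk last leaves $x$ before exiting $K_i$. Outside the event $R(x,L)$, that edge does not depend on $i$.

By (7.1) and Lemma 2, the $T_{K_i}$ disagree at $x$ with probability at most $C\varepsilon(L)$. This bound does not depend on the finite family. It therefore holds for the countable family of all finite $K\supset B(x,L)$. ∎

The limit $T$ has one edge out of each vertex and no cycle. It is an equivariant function of $U$, so its law is invariant under the group.

*Proof of Theorem 4(iii) and (iv).* When the event $\{y\in\Gamma_x\}$ occurs, it is witnessed by finitely many edges of $T$. The same is true of the event that $x$ and $y$ lie in the same tree, since this means that $\Gamma_x$ and $\Gamma_y$ meet.

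In Wilson's algorithm, the first event requires the walk from $x$ to visit $y$. The second requires the walks from $x$ and $y$ to intersect. By Fatou's lemma, (7.1) and (2.3),
$$\mathbb P(y\in\Gamma_x)\le\bar\alpha\liminf_{a\to\infty}u(x,y),\qquad \mathbb P(x,y\text{ in the same tree})\le\liminf_{a\to\infty}I_a(x,y).$$
Theorem 3 now gives (iii).

By Corollary 2, two independent uniform points of $B_L$ lie in the same tree with probability tending to zero. On the event that there are at most $m$ trees, the conditional probability of this is at least $1/m$. That event is therefore null for each $m$, which proves (iv). ∎

## 8. One end

Call a *configuration* a choice of one edge out of every vertex of $G$ that contains no cycle. If two configurations differ at finitely many vertices, the difference of their costs is well defined.

### 8.1. Finite modifications

**Lemma 4.** *Almost surely, every other configuration that differs from $T$ at finitely many vertices has strictly larger cost.*

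*Proof.* There are countably many modifications, so fix a finite set $D$ and a choice $\tau$ of one edge out of each vertex of $D$. Take $L$ so large that $B_L$ contains these edges, and take $K\supset B_L$.

Let $F$ be the event that some path of $T_K$, started at the head of an edge of $\tau$, leaves $B_L$ and later visits $D$. If a loop-erased path does this, so does the walk that produced it. By Wilson's algorithm, (7.1) and Lemma 3, we have $\sup_K\mathbb P(F)\to0$ as $L\to\infty$.

Suppose that $F$ fails, that $T_K=T$ on $B_L$, and that substituting $\tau$ in $T$ gives a different configuration. Then substituting $\tau$ in $T_K$ creates no cycle. Indeed, such a cycle would meet $D$. If it stayed in $B_L$, it would also appear in the modification of $T$. If it left $B_L$, the event $F$ would occur.

Since $T_K$ is the unique minimizer, the substitution strictly increases the cost. Let $K\uparrow V$ and then $L\to\infty$. ∎

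**Lemma 5.** *Resample independently the costs of the edges out of a finite set of vertices, and let $T'$ be the resulting forest. Almost surely $T$ and $T'$ differ at finitely many vertices.*

*Proof.* It suffices to resample at one vertex $x$. The arborescence $T_{K\setminus\{x\}}$ does not depend on the resampled costs. So it is enough to prove that, for $K\supset B(x,L)$,
$$\mathbb P\big(T_K\text{ and }T_{K\setminus\{x\}}\text{ differ outside }B(x,L)\big)\le C\varepsilon(L).\tag{8.1}$$
Applying this to both sets of costs, and letting $K\uparrow V$ and $L\to\infty$, gives the lemma.

Work at finite $a$, condition on $\omega$, and use the cycle popping form of Wilson's algorithm [23]. Each vertex of $K$ carries a stack of independent edges of law $\omega$. Cycles formed by the top edges are removed until none remains, and the result does not depend on the order of removal.

The removed cycles form a heap $H$ in the sense of [21]. Its partial order is generated by declaring $c<c'$ when $c$ and $c'$ share a vertex and $c$ is removed first. The probability of a heap is proportional to the product of $\omega_e$ over the edges of its cycles. So reversing the partial order preserves the law of $H$.

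Let $H^+$ consist of the cycles through $x$ and all cycles above them. Let $H^-$ consist of the cycles through $x$ and all cycles below them. By the reversal, the vertex sets covered by $H^+$ and by $H^-$ have the same law.

Run the algorithm on $K\setminus\{x\}$ with the same stacks. It removes exactly the cycles of $H\setminus H^+$. Thus, apart from $x$, the arborescences $T_K^a$ and $T^a_{K\setminus\{x\}}$ can differ only at vertices covered by $H^+$.

Now run the algorithm on $K$, beginning with the walk from $x$. By the time of its last visit to $x$, every cycle through $x$ has been removed, and hence so has all of $H^-$. So $H^-$ lies in $B(x,L)$ unless $R(x,L)$ occurs. Lemma 2 and (7.1) give (8.1). ∎

### 8.2. Proof of Theorem 4(ii)

The *past* of $x$ is the set of $y$ such that $x\in\Gamma_y$. Let $Z$ be the set of vertices with infinite past. We must show that $Z$ is empty. We will do so by merging two infinite pasts through a local change, as Hutchcroft [6] does for uniform spanning forests.

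The edge of $T$ out of a vertex of $Z$ leads to a vertex of $Z$. By local finiteness, each vertex of $Z$ also receives at least one edge from $Z$. The mass transport principle [9] then shows that, almost surely,
$$\text{each vertex of }Z\text{ receives exactly one edge of }T\text{ from }Z.\tag{8.2}$$

Suppose that $p=\mathbb P(x\in Z)>0$.

**Step 1: two disjoint infinite pasts.** Suppose that almost surely, among any two vertices of $Z$, one lies on the path of the other. Then part (iii) gives, for every finite $A$,
$$p^2|A|^2\le\mathbb E|Z\cap A|^2\le2\bar\alpha\sum_{x,y\in A}g(x,y).$$
The right side is $o(|A|^2)$ as $|A|\to\infty$, because $\bar g(j)\to0$. This is a contradiction.

So there are vertices $x_1,x_2$ such that, with positive probability, both belong to $Z$ and neither lies on the path of the other. Their pasts are then disjoint, and each contains an infinite backward ray. Condition on costs $U$ in this event, and fix a finite connected set $B$ containing $x_1$ and $x_2$.

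**Step 2: forcing $B$ into one tree.** Let $b$ be the last vertex of $\Gamma_{x_1}$ in $B$. Let $\tau$ consist of a spanning tree of $B$ directed towards $b$, together with the edge of $T$ out of $b$. Substituting $\tau$ in $T$ gives a configuration $\tilde T$, because $\Gamma_b$ never returns to $B$.

Resample the costs of the edges with tail in $B$. Call the new costs $U'$ and the new forest $T'$. For every $s$, the following event has positive probability: the edges of $\tau$ have new cost at most 1, and all other resampled edges have new cost at least $s$.

On this event, suppose that $T'$ uses a resampled edge outside $\tau$. By Lemma 5, the configurations $T$, $\tilde T$ and $T'$ differ at finitely many vertices. Using Lemma 4 for $T$, their cost differences satisfy
$$U'(T')-U'(\tilde T)\ \ge\ U(T)-U(\tilde T)+s-|B|-\sum_{\underline e\in B}U_e.$$
Choose $s$, depending on $U$, so that the right side is positive. This contradicts Lemma 4 for $T'$. Hence, with positive probability, $T'$ contains $\tau$. In that case $B$ lies in a single tree of $T'$; call its vertex set $S$.

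**Step 3: $T=T'$ outside $S$.** Both $S$ and its complement are closed under following the edges of $T'$. Consider two hybrids. The first uses $T$ on $S$ and $T'$ elsewhere, and the second uses $T'$ on $S$ and $T$ elsewhere. A cycle in either hybrid would lie entirely in $S$ or entirely outside $S$. So neither has a cycle.

The first hybrid is a finite modification of $T$, and the second is a finite modification of $T'$. The costs $U$ and $U'$ agree on edges with tail outside $S$, so these two modifications change the cost by opposite amounts. By Lemma 4, both modifications are trivial.

**Step 4: conclusion.** If $y\notin S$, Step 3 shows that the path of $T$ from $y$ never enters $S$. So the pasts of $x_1$ and $x_2$ in $T$ are contained in $S$. By Lemma 5, all but finitely many edges of the two backward rays belong to $T'$.

Thus one tree of $T'$ contains two disjoint backward rays. Their forward continuations merge at a vertex that receives two edges from vertices with infinite past. Since $T'$ has the same law as $T$, this contradicts (8.2). Therefore $p=0$. ∎

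### 8.3. The case of $\mathbb Z^d$

For $d\ge3$ we have $\bar g(j)\le C(1+j)^{2-d}$, so $\varepsilon(L)\le C(\log L)/L$ for $L\ge2$. Theorem 2(i) and (ii) follow from Theorem 4. The quantitative bound in Theorem 2(iv) was obtained in Section 7 from Corollary 2.

Finally, apply Theorem 4(iii) with $A=B_{2L}$. By translation invariance,
$$|B_L|\;\mathbb E|\Gamma_0\cap B_L|\le\bar\alpha\sum_{x,y\in B_{2L}}g(x,y)\le CL^{d+2}.$$
This proves Theorem 2(iii). The standard Green function estimates used here and in Corollary 2 can be found in [16]. ∎

## References

1. É. Bouchet, Sub-ballistic random walk in Dirichlet environment. *Electron. J. Probab.* 18 (2013).
2. E. Bolthausen, O. Zeitouni, Multiscale analysis of exit distributions for random walks in random environments. *Probab. Theory Related Fields* 138 (2007).
3. J. Bricmont, A. Kupiainen, Random walks in asymmetric random environments. *Comm. Math. Phys.* 142 (1991).
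4. N. Enriquez, C. Sabot, Edge oriented reinforced random walks and RWRE. *C. R. Math. Acad. Sci. Paris* 335 (2002).
5. J. Fröhlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* 50 (1976).
6. T. Hutchcroft, Wired cycle-breaking dynamics for uniform spanning forests. *Ann. Probab.* 44 (2016).
7. S. Kalikow, Generalized random walk in a random environment. *Ann. Probab.* 9 (1981).
8. R. Lyons, B. Morris, O. Schramm, Ends in uniform spanning forests. *Electron. J. Probab.* 13 (2008).
9. R. Lyons, Y. Peres, *Probability on Trees and Networks*. Cambridge University Press, 2016.
10. R. Lyons, Y. Peres, O. Schramm, Minimal spanning forests. *Ann. Probab.* 34 (2006).
11. T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158 (1988).
12. C. Newman, D. Stein, Ground-state structure in a highly disordered spin-glass model. *J. Stat. Phys.* 82 (1996).
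13. OpenAI, Directional transience implies ballisticity. Preprint (2026), github.com/openai/math.
14. R. Pemantle, Choosing a spanning tree for the integer lattice uniformly. *Ann. Probab.* 19 (1991).
15. G. Ray, A. Sen, Minimal spanning arborescence. arXiv preprint (2024).
16. G. Lawler, V. Limic, *Random Walk: A Modern Introduction*. Cambridge University Press, 2010.
17. C. Sabot, Random walks in random Dirichlet environment are transient in dimension $d\ge3$. *Probab. Theory Related Fields* 151 (2011).
18. C. Sabot, Random Dirichlet environment viewed from the particle in dimension $d\ge3$. *Ann. Probab.* 41 (2013).
19. C. Sabot, L. Tournier, Reversed Dirichlet environment and directional transience of random walks in Dirichlet environment. *Ann. Inst. Henri Poincaré Probab. Stat.* 47 (2011).
20. C. Sabot, L. Tournier, Random walks in Dirichlet environment: an overview. arXiv:1601.08219.
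21. G. X. Viennot, Heaps of pieces, I: basic definitions and combinatorial lemmas. *Lecture Notes in Math.* 1234, Springer, 1986.
22. A.-S. Sznitman, O. Zeitouni, An invariance principle for isotropic diffusions in random environment. *Invent. Math.* 164 (2006).
23. D. B. Wilson, Generating random spanning trees more quickly than the cover time. *Proc. 28th ACM Symposium on Theory of Computing* (1996).
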